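\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\EE}{\mathfrak{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\BPS}{BPS}
\DeclareMathOperator{\wt}{wt}

\title{A PBW theorem for K-theoretic Hall algebras of surfaces}
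\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a PBW theorem for the Hall algebra of all coherent sheaves on an arbitrary smooth complex projective surface, in algebraic K-theory with rational coefficients. The generators form the generalized kernel of an explicit operator, and they do not depend on the weight. As an application, we compute the algebraic K-theory of quasi-BPS categories of surfaces in terms of these generators.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hall algebras of surfaces}
Fix a smooth connected projective surface $S$ over $\C$ and a very ample divisor $H$. By a \emph{class} we mean the class of a nonzero coherent sheaf in the numerical Grothendieck group $N(S)$. Write $\MM_v$ for the stack of all coherent sheaves of class $v$. Exact sequences $0\to A\to E\to B\to 0$ with $A$ and $B$ of classes $a$ and $b$ form a correspondence
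\[\MM_a\times\MM_b\xleftarrow{\ q\ }\EE_{a,b}\xrightarrow{\ p\ }\MM_{a+b}.\]
For a stack $\X$, put $G_i(\X):=\varprojlim_U \big(K_i(D^b(U))\otimes\Q\big)$, where $U$ runs over the quasi-compact open substacks. The maps $p_*q^*$ make
\[\mathrm{KHA}(S):=\Q\oplus\bigoplus_v G_0(\MM_v)\]
into an associative algebra \cite{KV,PS,Z}. We twist $p_*q^*$ by a determinant line bundle, see Subsection \ref{product}, and call the resulting product $m$.

P\u adurariu \cite[Section 1.1]{P} asked whether such algebras have PBW decompositions, and whether they deform enveloping algebras. His own result \cite[Theorem 1.2]{P} concerns sheaves of dimension zero on surfaces with $H^1(S,\Q)=0$, and describes the image of their topological KHA in a shuffle algebra. He left open the case of algebraic K-theory, already for points. More recently, Bu--P\u adurariu--Toda \cite[\S1.1.4]{BPT} predicted that the rational K-theory of a stack of semistable objects has a decomposition finer than the one given by quasi-BPS categories. We obtain these results for sheaves of every dimension on every $S$.

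\subsection{Generators of a fixed slope}\label{slope}
Write the Hilbert polynomial of a class $v$ of dimension $n$ as $|v|\,p_v(t)/n!$ with $p_v$ monic. Order monic polynomials by declaring those of smaller degree to be larger, and by comparing those of equal degree at $t\gg0$. Let $\kappa(v)=c_1(v)\cdot K_S/\mathrm{rk}(v)$ if $n=2$, and let $\kappa(v)=0$ otherwise. The \emph{slope} of $v$ is $\tau(v):=(p_v,\kappa(v))$, with the lexicographic order. By Riemann--Roch, the Euler form $\chi$ is symmetric on classes of equal slope.

Let $\MM_v^{\sst}$ be the stack of $\tau$-semistable sheaves. We call $H$ \emph{generic} for $v$ if all Jordan--H\"older factors of Gieseker semistable sheaves of class $v$ have slope $\tau(v)$. This is automatic in rank zero. In the generic case, $\MM_v^{\sst}$ is the stack of Gieseker semistable sheaves.

Algebraic K-theory has no K\"unneth formula, even for $S\times S$. We therefore use products of stacks in place of tensor products. For a tuple of classes $\bv=(v_1,\dots,v_n)$, let $\MM_\bv=\prod_j\MM_{v_j}$. An \emph{unstable product} in $G_0(\MM_\bv)$ is an element in the image of $m_{a,b}$, applied in one factor, with $\tau(a)>\tau(b)$. We study the spaces
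\[\HH^{\sst}_\bv:=G_i(\MM^{\sst}_\bv)\quad(i\geq0\text{ fixed}),\qquad
\overline{\HH}_\bv:=G_0(\MM_\bv)\big/\,\overline{\langle\text{unstable products}\rangle}.\]
For $i=0$ they agree if, for example, $K_S$ is numerically trivial or $-K_S$ is globally generated. In general, the second one is the building block of $\mathrm{KHA}(S)$.

A \emph{refinement} $\bu$ of $\bv$ replaces each $v_j$ by a tuple of $k_j$ classes of slope $\tau(v_j)$ with sum $v_j$. Factors of equal slope are permuted with a sign $(-1)^{\chi(a,b)}$ whenever $a$ passes $b$. For subspaces $P_\bu$ stable under these permutations, set
\[\Sym(P)_\bv:=\bigoplus_{k_1,\dots,k_n\geq1}\Big(\bigoplus_{\bu}P_\bu\Big)^{\mathfrak S_{k_1}\times\cdots\times\mathfrak S_{k_n}},\]
where $\bu$ runs over the refinements with the given lengths $k_j$.

Let $\HH$ be $\HH^{\sst}$ or $\overline\HH$. Scalar automorphisms grade $\HH_v$ by a \emph{weight} $w\in\Z$. On classes of equal slope, the \emph{shifted weight} $\widetilde w:=w-\chi(v,v)/2$ is additive under $m$. In Section \ref{sec3} we construct a coproduct $\Delta_{a,b}$ with values in series. For $\tau(a)=\tau(b)$, let $\Delta_{a,b}^{+}$ be the sum of its terms with $\widetilde w_a/|a|\geq \widetilde w_b/|b|$. This sum is finite on each element. Define
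\begin{equation}\label{box}
\square:=\sum_{a+b=v,\ \tau(a)=\tau(b)}m_{a,b}\circ\Delta^+_{a,b}:\ \HH_v\to\HH_v .
\end{equation}
The same formula in the $j$th factor defines an operator $\square_j$ on $\HH_\bv$.

\begin{thm}\label{thm1}
The operators $\square_j$ on $\HH_\bv$ commute, and each is annihilated by a polynomial whose roots are nonnegative integers. Let $\pi_j$ be the projector onto the generalized kernel of $\square_j$, and let $P_\bv$ be the image of $\pi_1\cdots\pi_n$.
\begin{enumerate}
\item[(a)] The Hall product gives an isomorphism $\Sym(P)_\bv\xrightarrow{\sim}\HH_\bv$.
\item[(b)] For each class $v$, choose $F\in K_0(S)$ with $\chi(F,v)\neq0$. Multiplication by $\RHom(F,E_j)$ in the $j$th factor, followed by $\pi_j$, is an automorphism $z_j$ of $P_\bv$. Hence
\[P_\bv=\BPS_\bv[z_1^{\pm1},\dots,z_n^{\pm1}],\]
where $\BPS_\bv\subset P_\bv$ is the part of weight zero in every factor.
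\item[(c)] For each slope, the spaces $\HH_\bv$ have finite filtrations preserved by $m$ and $\Delta$. The induced maps on $\gr\HH$ satisfy the axioms of a cocommutative bialgebra, with the above sign rule. Its Lie algebra of primitive elements is $\gr P$.
\end{enumerate}
\end{thm}

Parts (a) and (c) say that $\HH$ is a filtered deformation of an enveloping algebra. Part (b) is the K-theoretic form of integrality, with $\Q[z^{\pm1}]=K_0(B\mathbb G_m)_\Q$ in the role usually played by $H^*(B\mathbb G_m)$. If all semistable sheaves of class $v$ are stable, then $\BPS_v\subset\HH_v^{\sst}$ is the G-theory of their moduli space.

\subsection{A PBW theorem for the whole KHA}
An \emph{HN type} of $v$ is a tuple with sum $v$ and strictly decreasing slopes. Take $\HH=\overline\HH$, and lift the spaces $P_\bu$ to $G_0(\MM_\bu)$ by arbitrary linear sections.

\begin{thm}\label{thm2}
For every class $v$, the Hall product
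\[\bigoplus_{\bv\ \text{an HN type of}\ v}\Sym\big(\BPS[z^{\pm1}]\big)_\bv\longrightarrow G_0(\MM_v)\]
is injective, and its image surjects onto $G_0(U)$ for every quasi-compact open $U\subset\MM_v$.
\end{thm}

Thus $\mathrm{KHA}(S)$ is a completion of the ordered product, over all slopes, of symmetric algebras on $\BPS[z^{\pm1}]$. No genericity of $H$ is required.

\subsection{K-theory of quasi-BPS categories}
Assume that $H$ is generic for $v$. A linear map $\delta:N(S)\to\Q$ with $\delta(v)\in\Z$ determines a quasi-BPS category $\mathbb M(v;\delta)$, whose definition is recalled in Section \ref{sec6}. Take $\HH=\HH^{\sst}$.

\begin{thm}\label{thm3}
For every $i\geq0$ there is an isomorphism
\[K_i\big(\mathbb M(v;\delta)\big)_\Q\cong\bigoplus_{k\geq1}\Big(\bigoplus_{\bu}\BPS_\bu\Big)^{\mathfrak S_k},\]
where $\bu=(u_1,\dots,u_k)$ runs over the refinements of $v$ with $\delta(u_j)-\frac12\chi(u_j,v-u_j)\in\Z$ for all $j$.
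\end{thm}

Suppose that $v=dv_0$ with $v_0$ primitive, and that the classes of all Jordan--H\"older factors are multiples of $v_0$. Put $w=\delta(v)$. The condition on $u_j=d_jv_0$ says that $d$ divides $d_j\big(w-\binom d2\chi(v_0,v_0)\big)$. The rational K-theory of $\mathbb M(v;\delta)$ therefore depends on $w$ only through
\[\gcd\Big(d,\ w-\tbinom d2\chi(v_0,v_0)\Big),\]
and it equals $\BPS_v$ when this number is $1$. For $v_0$ the class of a point, this is the algebraic version of \cite[Theorem 1.2]{P} asked for there. It needs neither a hypothesis on $H^1(S)$ nor passage to a shuffle algebra.

\subsection{The method}
Torus localization gives two formulas. The first is Green's formula for $\Delta\circ m$. The second expresses multiplication by suitable tautological classes in terms of $m$ and $\Delta$. It implies that indecomposable elements and primitive elements are both supported at the scalar automorphisms. On such elements, the braiding in Green's formula is a sign plus a nilpotent operator. A finite filtration then reduces Theorem \ref{thm1} to identities in a free algebra. We use neither a decomposition theorem nor a K\"unneth formula. Rational coefficients are needed throughout, and we do not treat the Hopf double, about which \cite{P} also asks.

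\subsection{Previous work}
In cohomology, PBW theorems were proved by Efimov \cite{E} and Davison--Meinhardt \cite{DM} for quivers, by Kapranov--Vasserot \cite{KV} for points on surfaces, and in \cite{DHS,BDIKP} for $2$-Calabi--Yau categories and symmetric stacks. For symplectic surfaces, Davison--Hennecart--Kinjo--Schiffmann--Vasserot \cite{DHKSV} apply the Milnor--Moore theorem to the cohomological Hall algebra of all sheaves. In K-theory, the closest results are \cite{P}, its counterpart for quivers \cite{P2}, and the computations of topological K-theory of quasi-BPS categories by P\u adurariu--Toda \cite{PT1,PT2}. Theorem \ref{thm3} has the same shape as their formulas.

Several of our tools adapt known ones. Coproducts defined by localization, and Green's formula for them, appear in \cite{D,La,Li}. Truncating a coproduct by slope is an idea of Negu\c t \cite{N}. The support argument is related to those of \cite{E,He} for linear quotient stacks and to nonabelian localization \cite{EG}. The operator $\square$ is a truncated Adams operation of a Hopf algebra, compare \cite{AL}. Section \ref{sec4} is a version of the Harder--Narasimhan recursion \cite{R}.

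\subsection{Structure of the paper}
Section \ref{sec2} constructs a localization map in G-theory, and Section \ref{sec3} deduces the two formulas from it. Section \ref{sec4} factors $\mathrm{KHA}(S)$ according to slopes. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}.

\subsection{Notations and conventions}
We abbreviate $G_i$ to $G$, and use its standard properties from \cite{T1}: localization, homotopy invariance for torsors under vector bundles, and the projective bundle theorem. G-theory depends only on the classical truncation, so stacks are classical until Section \ref{sec6}. Pullback to the zero locus of a section is defined by the Koszul complex.

The Grothendieck ring $K_0$ of vector bundles and the representation ring $R(\Gamma)$ of a group have rational coefficients. We put $e(V):=\sum_j(-1)^j[\Lambda^jV^\vee]$. The ring $\KK_\bv:=\varprojlim_{U\subset\MM_\bv}K_0(U)$ acts on $G(\MM_\bv)$. Capital letters such as $A,B,E$ also denote universal sheaves, and $\RHom(B,A)$ is taken along $S$.

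Our statements about some factors of a product of stacks hold, with the same proofs, in the presence of further factors. We call these \emph{spectators} and usually omit them.

\section{Localization in G-theory of stacks}\label{sec2}

\subsection{Preliminaries}
In this section, a \emph{quotient stack} is a stack $\X=[Q/\Gamma]$, where $Q$ is a separated algebraic space of finite type and $\Gamma$ is a product of parabolic subgroups of general linear groups. Let $T\subset\Gamma$ be a maximal torus. The following is a form of Thomason's concentration theorem.

\begin{prop}\label{nil}
There are finitely many points $x\in Q(\C)$, with stabilizers $T_x\subset T$, such that a power of the kernel of $K_0(\X)\to\prod_xR(T_x)$ annihilates $G_*(\X\times\Y)$ for every quotient stack $\Y$.
\end{prop}

\begin{proof}
Restriction from $\Gamma$ to $T$ is injective on G-theory, so assume $\Gamma=T$. By the generic slice theorem \cite[Proposition 4.10]{T2}, $\X_{\mathrm{red}}$ has a finite stratification by stacks $Q'\times BT'$ with $Q'$ connected and affine. Choose one point in each stratum. On a stratum, the kernel maps to $I\otimes R(T')$, where $I\subset K_0(Q')$ is the nilpotent ideal of classes of rank zero. Now use the localization sequences.
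\end{proof}

\subsection{The localization map}

\subsubsection{}
Let $\Grad\X=\mathrm{Map}(B\mathbb G_m,\X)$. It is the disjoint union of the stacks $\mathcal Z=[Q^\lambda/L]$, where $\lambda$ runs over the conjugacy classes of cocharacters and $L$ is the centralizer of $\lambda$ \cite[Section 1.4]{HL}. The groups $G(\mathcal Z)$ and $K_0(\mathcal Z)$ are graded by the $\lambda$-weight. Let $\widehat G(\mathcal Z)$ and $\widehat K_0(\mathcal Z)$ consist of the series whose weights are bounded above.

Call an element \emph{monic} if its term of highest weight is a unit. Monic elements are invertible as series. For a vector bundle $V$ on $\mathcal Z$, let $V^{\mathrm{mov}}$ be its part of nonzero weight. Then $e(V^{\mathrm{mov}})$ is monic, so $e(V^{\mathrm{mov}})\in\widehat K_0(\mathcal Z)$ is also defined for virtual bundles $V$.

\subsubsection{}\label{defl}
Let $i:Q^\lambda\to Q$ be the inclusion, and apply Proposition \ref{nil} to $[(Q\setminus Q^\lambda)/L]$. None of the groups $T_x$ contains $\lambda$. Choose characters $\psi_x$ of $T$ that are trivial on $T_x$ and nontrivial on $\lambda$. The product of the elements $1-\sigma\psi_x$, over all $x$ and all $\sigma$ in the Weyl group of $L$, is a monic element of $R(L)$.

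A power $h$ of this element kills $G^L_*(Q\setminus Q^\lambda)$, hence the kernel and cokernel of $i_*:G^L(Q^\lambda)\to G^L(Q)$. Since $h$ acts injectively on $G^L(Q^\lambda)$, the map $i_*$ is injective. For $x\in G(\X)$, write $hx=i_*y$ in $G^L(Q)$ and set
\[\ell(x):=e(\mathrm{Lie}\,\Gamma/\mathrm{Lie}\,L)\,h^{-1}y\in\widehat G(\mathcal Z).\]
This does not depend on the monic element $h$. If $\lambda$ is central and acts trivially on $Q$, then $\ell$ is the identity.

\begin{prop}\label{loc}
The map $\ell$ is $K_0(\X)$-linear and independent of the presentation of $\X$. Let $f:\X'\to\X$ be a morphism of quotient stacks.
\begin{enumerate}
\item[(a)] If $f$ is representable and proper, then $\ell f_*=(\Grad f)_*\,\ell$.
\item[(b)] If $f$ is representable, separated and smooth, then
\begin{equation}\label{pull}
\ell f^*=e(\mathbb T_f^{\mathrm{mov}})^{-1}(\Grad f)^*\,\ell.
\end{equation}
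The same holds if $\X'$ is the zero locus of a section of a vector bundle $V$. In that case $\mathbb T_f=-V$, and $\Grad\X'$ is cut out by the induced section of the weight zero part of $V$.
\item[(c)] On $\X_1\times\X_2$, the homogeneous components of $\ell$ for gradings of the first factor commute with those for gradings of the second.
\end{enumerate}
\end{prop}

\begin{proof}
Linearity is the projection formula. We first prove (a) and (b) for a $\Gamma$-equivariant map $f:Q'\to Q$. Part (a) is functoriality of pushforward. For (b), base change along $i$ reduces us to the case $Q=Q^\lambda$, $\Gamma=L$.

If $f$ is smooth, then $i':Q'^\lambda\to Q'$ is a regular embedding with normal bundle $\mathbb T_f^{\mathrm{mov}}$, and $Q'^\lambda$ is smooth over $Q$. Apply $i'^*$ to $hf^*x=i'_*y$. The self-intersection formula gives $h\,(\Grad f)^*x=e(\mathbb T_f^{\mathrm{mov}})\,y$, as required. If $Q'$ is a zero locus, the section lies in the weight zero part of $V$. Its Koszul complex then splits off a factor with class $e(V^{\mathrm{mov}})$.

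Next take two presentations $[Q/\Gamma]$ and $[Q_1/\Gamma_1]$ of $\X$. The projection $Q\times_\X Q_1\to Q$ is smooth and $\Gamma\times\Gamma_1$-equivariant, with relative tangent bundle $\mathrm{Lie}\,\Gamma_1$. Letting $\Gamma_1$ act trivially on $Q$ multiplies $\ell$ by $e((\mathrm{Lie}\,\Gamma_1)^{\mathrm{mov}})$, and \eqref{pull} divides by the same class. So both presentations give the same map as $Q\times_\X Q_1$.

For (c), choose $h_j\in R(L_j)$ as in Subsection \ref{defl}, and write $h_1h_2x=(i_1\times i_2)_*y$. In either order, the result is a bihomogeneous component of $e_1h_1^{-1}e_2h_2^{-1}y$, where $e_j=e(\mathrm{Lie}\,\Gamma_j/\mathrm{Lie}\,L_j)$.
\end{proof}

In particular, $\ell$ commutes with restriction to open substacks. It therefore extends to stacks whose quasi-compact opens are quotient stacks, such as $\MM_\bv$ and $\EE_{a,b}$. Its homogeneous components are continuous, and its values have weights bounded above on each quasi-compact open.

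\section{The product and the coproduct}\label{sec3}

\subsection{Tautological bundles}\label{taut}
Fix a bounded family of sheaves and integers $0\ll n_0\ll n_1\ll n_2$. For $E$ in the family, put $E^{(0)}=E$ and
\[W_j(E)=H^0\big(E^{(j)}(n_j)\big),\qquad E^{(j+1)}=\ker\big(W_j(E)\otimes\mathcal O(-n_j)\twoheadrightarrow E^{(j)}\big).\]
Then $\RHom(B,A)$ is represented by the complex of vector bundles $C^0\to C^1\to C^2$, where
\[C^j=\Hom\big(W_j(B),H^0(A(n_j))\big)\quad(j=0,1),\qquad C^2=\Hom(B^{(2)},A).\]
Here $C^2$ is a vector bundle because $\Ext^{>2}(B,A)=0$. It is a subbundle of $\Hom\big(W_2(B),H^0(A(n_2))\big)$. Set
\[\V(E):=\bigoplus_{j=0}^2\Big(W_j(E)\oplus H^0(E(n_j))\Big).\]
On the given family, $\V$ is a faithful exact linear functor. Every $C^j$ is a subbundle of $\Hom(\V(B),\V(A))$.

The class of $\V$ is an integral combination of the classes $\RHom(\mathcal O(-n_j),E)$. So its exterior powers and its inverse determinant are restrictions of elements of $\KK_v$.

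\subsection{The product}\label{product}

\subsubsection{}\label{qpull}
Let $\mathcal W$ be the zero locus of the differential $C^1\to C^2$ in the total space of $C^1$. It is a $C^0$-torsor over $\EE_{a,b}$. The map $q^*$ is pullback to $C^1$, then to $\mathcal W$, followed by the isomorphism $G(\mathcal W)\cong G(\EE_{a,b})$ \cite{KV,PS}.

The map $\Grad\mathcal W\to\Grad\EE_{a,b}$ is again a torsor under a vector bundle. Applying Proposition \ref{loc}(b) to the three maps, we see that \eqref{pull} holds for $q$, with $\mathbb T_q=-\RHom(B,A)$.

\subsubsection{}
Scaling the extension class gives an $\mathbb A^1$-homotopy from $p$ to $\oplus\circ q$. Hence $p_*q^*$ is linear over $\KK_{a+b}$, which acts on the source through the direct sum map.

Choose an additive section $b\mapsto F_b$ of $K_0(S)\to N(S)$, with integral coefficients. Put
\[t(A,B):=\det\RHom(F_b,A),\qquad m_{a,b}(x):=p_*q^*\big(t(A,B)\,x\big).\]
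The class $t$ is multiplicative under direct sums in each variable, so $m$ is associative. It is continuous and $\KK$-linear, and it raises the total weight by $\chi(b,a)$.

\subsection{The coproduct}
The stack $\MM_a\times\MM_b$ is the open and closed part of $\Grad\MM_{a+b}$ where $A$ has degree $1$ and $B$ has degree $0$. Whenever $A$ and $B$ have different degrees, we can form the series
\[\xi(A,B):=t(A,B)^{-1}\,e\big(\RHom(B,A)\big)^{-1},\qquad \beta(A,B):=\xi(B,A)/\xi(A,B).\]
Define
\[\Delta_{a,b}:=\xi(A,B)\,\ell:\ G(\MM_{a+b})\to\widehat G(\MM_a\times\MM_b).\]
More generally, let $\bv=\bv'+\bv''$, with zero entries allowed. Put the primed sheaves in degree $1$ and the others in degree $0$, and set $\Delta_{\bv',\bv''}:=\prod_j\xi(E_j',E_j'')\cdot\ell$.

\begin{prop}\label{green}
For $a+b=c+d$,
\[\Delta_{c,d}\circ m_{a,b}=\sum\,(m_{a',b'}\boxtimes m_{a'',b''})\circ\beta(A'',B')\circ\Delta_{(a',b'),(a'',b'')}.\]
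The sum runs over $a=a'+a''$ and $b=b'+b''$ with $a'+b'=c$, zero being allowed. It is finite on every quasi-compact open. The formula also holds in the presence of other factors, which $\Delta$ may split.
\end{prop}

\begin{proof}
The part of $\Grad\EE_{a,b}$ over $\MM_c\times\MM_d$ is the disjoint union of the stacks $\EE_{a',b'}\times\EE_{a'',b''}$. On each of them $\Grad p=p\times p$ and $\Grad q=q\times q$. The weight zero part of $C^\bullet$ is the sum of the complexes for the two factors, and
\[\mathbb T_q^{\mathrm{mov}}=-\RHom(B'',A')-\RHom(B',A'').\]
Proposition \ref{loc}(a) and Subsection \ref{qpull} give
\[\ell\circ m_{a,b}=\sum(m\boxtimes m)\circ\xi(A',B'')^{-1}\xi(A'',B')^{-1}\circ\ell.\]
Multiply by $\xi(C,D)$. By linearity, it passes through $m\boxtimes m$ and becomes
\[\xi(A',A'')\,\xi(A',B'')\,\xi(B',A'')\,\xi(B',B'').\qedhere\]
\end{proof}

By Propositions \ref{loc}(c) and \ref{green}, products and homogeneous components of coproducts commute when they act on different factors.

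\subsection{An inversion formula}\label{invsetup}
Let $U\subset\MM_v$ be a quasi-compact open, and put $U_{a,b}=\{(A,B):A\oplus B\in U\}$. Let $\Lambda$ be the finite set of pairs of classes with $U_{a,b}\neq\emptyset$. Choose a quasi-compact open $U'\supset U$ such that $q(p^{-1}U)\subset U'_{a,b}$ for all $(a,b)\in\Lambda$. Construct $\V$ for the sheaves in $U'$ and their direct summands, and let $N$ be its rank on $U'$.

For $0<j<N$, write $\C^N=V_1\oplus V_2$ with $\dim V_1=j$. Let $L=GL(V_1)\times GL(V_2)$ and
\[\rho:=e\big(\Hom(V_1,V_2)\big)=\prod_{r\leq j<s}(1-x_r/x_s),\qquad\bar\rho:=e\big(\Hom(V_2,V_1)\big).\]
These elements of $R(L)$ differ by a unit. Let $\Tr:R(L)\to R(GL_N)$ be the sum over $\mathfrak S_N/(\mathfrak S_j\times\mathfrak S_{N-j})$. Let $\Lambda_j\subset\Lambda$ consist of the pairs for which $\V(A)$ has rank $j$. For these pairs, $R(L)$ acts through $(\V(A),\V(B))$.

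\begin{prop}\label{inv}
There is an integer $n_U$ with the following property. Let $0<j<N$, $f\in\rho^{n_U}R(L)$, and $x\in G(U')$. Then $f\Delta_{a,b}(x)$ has finitely many terms on $U'_{a,b}$, and in $G(U)$ we have
\begin{align}
\Tr(f)\cdot x&=\sum_{(a,b)\in\Lambda_j}m_{a,b}\big(f\Delta_{a,b}(x)\big),\label{inv1}\\
m_{a,b}\big(f\Delta_{a,b}(x)\big)&=m_{b,a}\big(f^{\mathrm{op}}\Delta_{b,a}(x)\big).\label{inv2}
\end{align}
Here $f^{\mathrm{op}}$ is obtained by exchanging the two blocks.
\end{prop}

\begin{proof}
Let $Q$ be the frame bundle of $\V$ over $U$, and let $\lambda$ have weight $1$ on $V_1$ and $0$ on $V_2$. Then $[Q^\lambda/L]=\bigsqcup_{\Lambda_j}U_{a,b}$.

The stabilizer in $T$ of a framed sheaf $E$ is the group of units of the algebra of endomorphisms of $E$ that are diagonal in the frame. Such an algebra consists of the diagonal matrices constant on the blocks of a partition of $\{1,\dots,N\}$. If the point is not fixed by $\lambda$, some block contains indices $r\leq j<s$, so $\rho$ vanishes on the stabilizer. By Proposition \ref{nil}, we may take $h=\rho^n$ in Subsection \ref{defl}. Fix one $n$ that works for all $j$, for both $U$ and $U'$.

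Each $e(C^k)$ divides $\bar\rho$, so $\rho^2\xi(A,B)$ has finitely many terms. Hence so does $f\Delta_{a,b}(x)$ when $\rho^{n+2}$ divides $f$.

Write $\rho^nx=\sum_{\Lambda_j}i_*y_{a,b}$ in $G^L(Q)$, so that $\ell(x)=\bar\rho\rho^{1-n}y_{a,b}$ on $U_{a,b}$. Let $\Gamma^+\subset GL_N$ be the stabilizer of $V_1$. The map $\gamma:[Q/\Gamma^+]\to U$ is a Grassmann bundle, and
\[G([Q/\Gamma^+])=G^L(Q)=R(L)\otimes_{R(GL_N)}G(U).\]
Under this identification, $\gamma_*(\rho\cdot-)=\Tr\otimes\mathrm{id}$ by the Weyl character formula.

Over $U$ we have $p=\gamma\iota$, where the proper map $\iota$ sends $A\subset E$ to $\V(A)\subset\V(E)$. Consider two elements of $G([Q/\Gamma^+])$:
\[\eta=\iota_*q^*\big(t\,f\Delta_{a,b}(x)\big),\qquad \eta'=i_*\big(f\rho^{1-n}y_{a,b}\big).\]
We compute their localizations on the part $[Q^\lambda/L]$ of $\Grad[Q/\Gamma^+]$.

The preimage of this part under $\Grad\iota$ consists of the graded extensions with $A$ in degree $1$ and $B$ in degree $0$. It maps isomorphically to $U_{a,b}$, and all of $\mathbb T_q$ has nonzero weight on it. So $\ell(\eta)$ equals $\xi^{-1}f\Delta_{a,b}(x)=f\ell(x)$ on $U_{a,b}$, and vanishes on the other pieces. On the other hand,
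\[\ell(\eta')=\bar\rho f\rho^{1-n}y_{a,b},\]
which is the same element.

By the definition of $\ell$, it follows that $\rho^n(\eta-\eta')=0$. Both elements are $R(L)$-linear in $f$, so $\eta=\eta'$ once $f$ is divisible by $\rho^{n_U}$ with $n_U=2n+2$. Applying $\gamma_*$, we get
\[m_{a,b}\big(f\Delta_{a,b}(x)\big)=(\Tr\otimes\mathrm{id})\,i_*\big(f\rho^{-n}y_{a,b}\big).\]
Summing over $\Lambda_j$ gives \eqref{inv1}. The right side does not change when the blocks are exchanged, which gives \eqref{inv2}.
\end{proof}

Let $\mathfrak b\subset R(GL_N)$ be the ideal generated by the elements $\Tr(f)$ in the proposition, for all $j$.

\begin{prop}\label{centre}
A diagonal matrix on which $\mathfrak b$ vanishes is scalar.
\end{prop}

\begin{proof}
Order the entries of a nonscalar matrix $g$ so that the first $j$ are equal and differ from all the others. Then $\rho(g)\neq0$. Moreover $g$ is not $L$-conjugate to its translates by the nontrivial cosets in $\Tr$. So some $f\in\rho^{n_U}R(L)\otimes\C$ is $1$ at $g$ and $0$ at these translates, and then $\Tr(f)(g)=1$.
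\end{proof}

\section{Harder--Narasimhan factorization of the KHA}\label{sec4}

\subsection{HN types}\label{types}
The slope $\tau(a+b)$ lies strictly between $\tau(a)$ and $\tau(b)$ unless all three are equal. Every sheaf has an HN filtration for $\tau$, obtained by refining the Gieseker HN filtration using $\kappa$. A bounded family has finitely many HN types.

Write $a\prec b$ if $(\tau(a),|a|)<(\tau(b),|b|)$ lexicographically. For HN types of $v$, write $\bv\prec\bv'$ if $v_j\prec v'_j$ at the first entry where they differ. This is a partial order. The maximal destabilizing subsheaf is $\succ$ every other nonzero subsheaf. By induction, if $E$ has a filtration whose classes form an HN type $\bv$, then the HN type of $E$ is $\succeq\bv$, with equality only if this filtration is the HN filtration.

Let $\Sigma_\bv\subset\MM_v$ be the stratum of sheaves of HN type $\bv$. Since Quot schemes are proper, every sheaf in its closure has a filtration of type $\bv$.

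\subsection{The spaces $\overline\HH$}

\subsubsection{}
For a class $v$ of dimension $n\geq1$, let $\mu(v)$ be the coefficient of $t^{n-1}$ in $p_v$. Choose $k\geq0$ such that $kH-K_S$ is globally generated. Then $\omega_S$ is a subbundle of $\mathcal O(k)^{\oplus r}$ for some $r$, so
\begin{equation}\label{ext}
\Ext^2(B,A)^\vee\subset\Hom(A,B(k))^{\oplus r}.
\end{equation}
Let $U_v\subset\MM_v$ be the open substack of pure sheaves with $\mu_{\max}\leq\mu(v)+2k|v|$. In dimension zero, let $U_v=\MM_v$. Put $U_\bv=\prod_jU_{v_j}$.

The union of the $U_v$ with a given Hilbert polynomial is quasi-compact \cite[Theorem 3.3.7]{HuL}. In particular, a tuple has only finitely many refinements $\bu$ with $U_\bu\neq\emptyset$.

\begin{prop}\label{discrete}
The space $\overline\HH_\bv$ is the quotient of $G_0(U_\bv)$ by the span of the restrictions of unstable products.
\end{prop}

\begin{proof}
Restriction maps are surjective on $G_0$, and we can treat one factor at a time. So we must show that, for a quasi-compact open $U'\supset U_v$, the kernel of $G_0(U')\to G_0(U_v)$ is spanned by restrictions of unstable products.

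Let $\bv$ be a maximal HN type occurring in $U'\setminus U_v$. A sheaf with a filtration of type $\bv$ is not in $U_v$. If it lies in $U'$, this filtration is its HN filtration, by maximality. In particular, $\Sigma_\bv\cap U'$ is closed in $U'$. By induction on the number of strata, it suffices to show that the classes supported on it are restrictions of unstable products.

Either the entries of $\bv$ have different dimensions, or $\mu$ drops by more than $2k$ between two consecutive entries. Cut $\bv=(\bv',\bv'')$ at such a place. Let $a$ and $b$ be the sums of the two parts, and put $O=\Sigma_{\bv'}\times\Sigma_{\bv''}$. On $O$ we have $\Hom(B,A[2])=0$ by \eqref{ext}, and $\Hom(A,B)=0$. So $q$ is a vector bundle stack near $O$, and $q^*:G_0(O)\to G_0(q^{-1}O)$ is bijective.

By the previous paragraph,
\[q^{-1}(\overline O)\cap p^{-1}(U')=q^{-1}(O)\cap p^{-1}(U').\]
On this stack, $p$ is proper and unramified, with one point in each nonempty geometric fibre. It is thus a closed immersion into $U'$, with image $\Sigma_\bv\cap U'$. Hence every class supported on $\Sigma_\bv\cap U'$ is the restriction of $m_{a,b}(y)$ for some $y$ supported on $\overline O$.
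\end{proof}

If $K_S$ is numerically trivial or $-K_S$ is globally generated, then $\Ext^2(B,A)=0$ at every cut of an HN filtration. The proof then applies with $\MM_v^{\sst}$ in place of $U_v$, and gives $\overline\HH_\bv=G_0(\MM_\bv^{\sst})$.

\subsubsection{}\label{descent}
Fix a slope $\tau$. We check that the constructions of Section \ref{sec3} make sense on $\HH=\HH^{\sst}$ and on $\HH=\overline\HH$, and that Proposition \ref{green} and \eqref{inv1} hold there with all sums restricted to classes of slope $\tau$.

Semistable sheaves of slope $\tau$ are closed under extensions and direct summands, and under subsheaves and quotients of slope $\tau$. So for $\HH^{\sst}$ the proofs apply unchanged, with $U=U'=\MM_v^{\sst}$.

Now consider $\overline\HH$. The action of $\KK$ descends by linearity, and $m$ descends by associativity. In Proposition \ref{green}, let $c$ and $d$ have slope $\tau$. A term is an unstable product unless $a'$ and $a''$ are each zero or of slope $\leq\tau$. If $\tau(a)>\tau$, no term survives, so $\Delta$ descends. If $\tau(a)=\tau$, the surviving terms involve only classes of slope $\tau$. Finally, apply Proposition \ref{inv} with $U=U_v$. By \eqref{inv2}, each term of \eqref{inv1} with $\tau(a)\neq\tau(b)$ is an unstable product.

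In both cases $\HH_\bv$ is a quotient of the G-theory of a quasi-compact stack. Hence $\Delta(x)$ has weights bounded above, and \eqref{box} is well defined.

\subsection{The factorization}

\begin{prop}\label{hn}
Choose linear sections $s_\bv:\overline\HH_\bv\to G_0(\MM_\bv)$ for all HN types $\bv$ of $v$. Then
\[\sum_\bv m\circ s_\bv:\ \bigoplus_\bv\overline\HH_\bv\to G_0(\MM_v)\]
is injective, and its image surjects onto $G_0(U)$ for each quasi-compact open $U$.
\end{prop}

\begin{proof}
\emph{Injectivity.} Let $\bv=(v_1,\dots,v_n)$ be an HN type. Apply a homogeneous component of $\Delta_{v_1,v-v_1}$, split off $v_2$ from the second factor in the same way, and continue. Then project to $\overline\HH_\bv$. Let $r_\bv$ denote any map obtained in this way.

We claim that $r_\bv\circ m_{a,b}=0$ if $\tau(a)>\tau(v_1)$. For $n=1$ this is the definition of $\overline\HH$. In general, apply Proposition \ref{green} with $c=v_1$. A term survives only if $a'$ is zero or has slope $\leq\tau(v_1)$. By induction, it also requires that $a''$ is zero or has slope $\leq\tau(v_2)$. The claim follows.

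If $\tau(a)=\tau(v_1)$, the same conditions force $a''=0$ and $v_1=a+b'$. Then either $a\prec v_1$, or $a=v_1$ and the only surviving term is the identity.

By induction on $n$, the map $r_\bv$ therefore kills products of HN type $\bv'$ unless $\bv'\preceq\bv$. On products of type $\bv$, the maps $r_\bv$ recover the homogeneous components of the class in $\overline\HH_\bv$. Given a relation, apply the maps $r_\bv$ for a minimal $\bv$ occurring in it. This proves injectivity.

\emph{A chain condition.} Let $X$ be the set of HN types that are the types of filtrations of sheaves in $U$. We show that $X$ has no infinite increasing chain.

By Macaulay's classification \cite{M}, the Hilbert polynomials of subschemes of a projective space are well ordered. So are the sums of a fixed number of them. Up to a fixed shift of the variable, the Hilbert polynomials of quotients of sheaves in a bounded family are such sums. Hence the Hilbert polynomials of subsheaves satisfy the ascending chain condition.

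It follows that multiplicities of subsheaves are bounded in each dimension, and thus that the types in $X$ have bounded length. Each Hilbert polynomial comes from finitely many classes of subsheaves. So the first entries of an increasing chain in $X$ stabilize. The corresponding quotients again form a bounded family, and we repeat the argument for the next entry.

\emph{Surjectivity.} We show by Noetherian induction on $\bv\in X$ that $m(y)|_U$ lies in the image for all $y\in G_0(\MM_\bv)$. The case $\bv=(v)$ is the assertion. Products of HN types outside $X$ vanish on $U$.

Subtract from $y$ the lift of its class in $\overline\HH_\bv$. By continuity, we may then assume that $y$ is an unstable product. So $m(y)$ is a product for the tuple obtained by replacing some $v_j$ by $(a,b)$ with $\tau(a)>\tau(v_j)$.

Coarsen this tuple by taking its $\prec$-largest initial partial sum, and repeating with the remaining entries. The result is an HN type $\bv'$. All partial sums of $\bv$ are still available, and $a\succ v_j$, so $\bv'\succ\bv$. By associativity, $m(y)$ is a product of type $\bv'$, and the induction hypothesis applies.
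\end{proof}

\section{The PBW theorem}\label{sec5}

Let $\HH$ be $\HH^{\sst}$ or $\overline\HH$. We fix a slope, and all classes other than spectators have this slope. In the case of $\HH^{\sst}$, we now write $U_v$ for $\MM_v^{\sst}$. Each class $v$ has a bundle $\V$ and an ideal $\mathfrak b$, given by Subsection \ref{invsetup} for $U=U_v$.

\subsection{A filtration}

\subsubsection{}
Let $J_\bu\subset\KK_\bu$ be the ideal of elements whose multihomogeneous components all have rank zero.

\begin{prop}\label{support}
Let $M$ be a subquotient of the $\KK_\bu$-module $\HH_\bu$ that is killed by the ideal $\mathfrak b$ of every factor. Then a power of $J_\bu$ kills $M$.
\end{prop}

\begin{proof}
Use the frame bundles of $\V$ to write $U_\bu=[Q/\Gamma]$ with $\Gamma=\prod_jGL_{N_j}$. Take points $x$ as in Proposition \ref{nil}, and let $K$ be the image of $\KK_\bu$ in $\prod_xR(T_x)$. By Subsection \ref{taut}, $K$ contains the image of $R(\Gamma)$. The ring $\prod_xR(T_x)$ is finite over $R(\Gamma)$. Hence $K$ is Noetherian, and each of its primes is the restriction of a prime of some $R(T_x)$.

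By Proposition \ref{centre}, the ideals $\mathfrak b$ vanish together on $T_x$ only at scalar automorphisms. The ideal $J_\bu$ vanishes there too. So $J_\bu$ is nilpotent in the quotient of $K$ by the ideals $\mathfrak b$. The kernel of $\KK_\bu\to K$ acts nilpotently by Proposition \ref{nil}, and the statement follows.
\end{proof}

\subsubsection{}
Let $C_\bu$ be the quotient of $\HH_\bu$ by the products from proper refinements. By \eqref{inv1} and Proposition \ref{support}, a power of $J_\bu$ kills $C_\bu$. Define
\[F^{k,j}\HH_\bv:=\sum_{\mathrm{length}(\bu)=k}m\big(J_\bu^{\,j}\HH_\bu\big)+\sum_{\mathrm{length}(\bu)>k}m(\HH_\bu),\]
where $\bu$ runs over the refinements of $\bv$, and order the pairs $(k,j)$ lexicographically.

We have $F^{k,j}=F^{k+1,0}$ for $j\gg0$, and $F^{k,0}=0$ for $k>\sum_r|v_r|$. So $F$ is a finite decreasing filtration by graded $\KK_\bv$-submodules. Products and permutations preserve it. The space $\gr\HH_\bv$ is spanned by products of elements of the spaces $J_\bu^{\,j}C_\bu/J_\bu^{\,j+1}C_\bu$.

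\subsubsection{}\label{free}
Take a multihomogeneous element $y\in J_\bu^{\,j}C_\bu/J_\bu^{\,j+1}C_\bu$, with $\bu$ of length $k$. Let $\F$ be the free associative algebra on primitive letters $X_1,\dots,X_k$. Give $X_r$ the class and the shifted weight of the $r$th factor of $y$.

Consider an $n$-tuple of nonempty words that uses each letter exactly once. It prescribes a permutation of the factors, followed by a product in $n$ groups. Applying these operations to $y$, with the sign rule of Subsection \ref{slope}, defines a linear map
\[\mathrm{ev}_y:\ \big(\F_+^{\otimes n}\big)_{\mathrm{multilinear}}\to\bigoplus_{\mathrm{length}(\bv)=n}\gr\HH_\bv,\]
where $\F_+$ is the augmentation ideal. The images of the maps $\mathrm{ev}_y$ span the target.

\begin{prop}\label{transfer}
The homogeneous components of $\Delta$ preserve the filtration $F$. The maps $\mathrm{ev}_y$ intertwine the product, the reduced coproduct and the permutations of tensor powers of $\F$ with $m$, $\Delta$ and the signed permutations on $\gr\HH$.
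\end{prop}

\begin{proof}
Only the statements about $\Delta$ need proof. Take ranks of homogeneous components, and record the weights of $A$ and $B$ by variables $s_A$ and $s_B$. Then $\xi(A,B)$ becomes
\[s_A^{-\chi(a,b)}(1-s_B/s_A)^{-\chi(a,b)}=(s_A-s_B)^{-\chi(a,b)}.\]
Since $\chi$ is symmetric, all components of $\beta(A,B)-(-1)^{\chi(a,b)}$ lie in $J_{(a,b)}$.

Let $\tilde y\in J_\bu^{\,j}\HH_\bu$, and compute $\Delta\,m(\tilde y)$ by repeated use of Proposition \ref{green}. A term in which some $u_r$ splits into two nonzero classes lies in $F^{k+1,0}$.

In each remaining term, $\ell$ is the identity. Such a term is indexed by the subset of factors that move to the first output. It is obtained by multiplying $\tilde y$ by one series $\beta$ for each pair of factors that cross, reordering, and applying $m$. Its components lie in $F^{k,j}$, and modulo $F^{k,j+1}$ we may replace each $\beta$ by its sign. What remains is the formula for the coproduct of a word in primitive letters.
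\end{proof}

In particular, $\Delta$ has finitely many terms on each element of $\gr\HH$. Call an operator \emph{elementary} if it is built from products, coproducts, permutations, and projections onto sets of classes and weights. By Proposition \ref{transfer}:
\begin{equation}\label{principle}
\parbox{0.85\textwidth}{An identity between elementary operators that holds in all the algebras $\F$ also holds on $\gr\HH$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}

\subsubsection{The projectors}
Let $\mathcal L\subset\F$ be the free Lie algebra, so $\F=U(\mathcal L)$. The operator $\square$ on $\F$ kills $\mathcal L$ and preserves the PBW filtration. Consider a monomial in $\Sym^n\mathcal L$ with homogeneous factors. It is an eigenvector of $\square$. The eigenvalue counts the proper nonempty subsets of the factors whose ratio $\widetilde w/|\cdot|$ is at least that of the complement. For $n\geq2$ this number lies between $1$ and $2^n$.

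Put $g(t)=\prod_{r=1}^{2^{|v|}}(1-t/r)^{|v|}$. In class $v$, the operator $g(\square)$ is then a projector of $\F$ onto $\mathcal L$. So $\square\,g(\square)=0$ and $\Delta\,g(\square)=0$. By \eqref{principle}, these identities hold on $\gr\HH$.

The filtration is finite, so a power of $\square\,g(\square)$ vanishes on $\HH_v$. The projector $\pi$ is therefore a polynomial in $\square$, and it induces $g(\square)$ on $\gr\HH_v$. The operators $\square_j$ commute because they act on different factors.

The image of $g(\square)$ on $\gr\HH_v$ consists of primitive elements. Conversely, primitive elements are killed by $\square$. So $\gr P$ is the primitive part. The bialgebra axioms, cocommutativity, and closure of $\gr P$ under the signed commutator follow from \eqref{principle}. This proves (c).

\subsubsection{Part (a)}\label{parta}
First let $\bv=(v)$. In $\F$, the product gives an isomorphism $\bigoplus_{n\geq1}(\mathcal L^{\otimes n})^{\mathfrak S_n}\to\F_+$. Its inverse is the elementary operator
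\[\nu=\sum_{n\geq1}\frac1{n!}\,\varepsilon^{\otimes n}\circ\Delta^{(n)},\qquad
\varepsilon=\sum_{r\geq1}\frac{(-1)^{r-1}}r\,m^{(r)}\circ\Delta^{(r)},\]
where $m^{(r)}$ and $\Delta^{(r)}$ are the $r$-fold product and reduced coproduct \cite[Chapter 3]{Re}.

The source is the image of an elementary idempotent, namely the symmetrizer composed with the projectors $g(\square_j)$. By \eqref{principle}, $\nu$ is inverse to $\gr\Sym(P)_v\to\gr\HH_v$. Since the filtrations are finite, $\Sym(P)_v\to\HH_v$ is an isomorphism.

For a general tuple, apply this to each factor in turn, with the others as spectators. The operators used for one factor commute with the idempotents on the other factors, so the decompositions combine to give (a).

\subsubsection{Part (b)}
Work in one factor. Since $\Delta$ is $\KK_v$-linear, the primitive part $\gr P_v$ is a $\KK_v$-submodule of $\gr\HH_v$.

Let $x\in F^{k,j}$ represent a primitive element. All components of $\Delta(x)$ lie in $F^{k,j+1}$. By \eqref{inv1}, $\Tr(f)\,x$ is a finite sum of products of components of $f\Delta(x)$, so it also lies in $F^{k,j+1}$. Thus $\mathfrak b$ kills $\gr P_v$. By Proposition \ref{support}, $J_v$ acts nilpotently on it.

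The class $c=\RHom(F,E)$ has weight one and rank $r=\chi(F,v)\neq0$, so $cc^\vee-r^2\in J_v$. Hence $c$ acts invertibly on $\gr P_v$. The filtered map $z=\pi\circ c:P_v\to P_v$ induces $c$ on $\gr P_v$, so it is an automorphism raising the weight by one. It commutes with the operators on other factors. This proves (b). \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $\bv$ be an HN type. By Theorem \ref{thm1}(a), multiplying the chosen lifts within each slope gives a section
\[\overline\HH_\bv\cong\Sym(P)_\bv\to G_0(\MM_\bv).\]
Apply Proposition \ref{hn} to these sections, and describe $P$ by Theorem \ref{thm1}(b). \qed

\section{K-theory of quasi-BPS categories}\label{sec6}

Fix $v$ and $\delta$ as in Theorem \ref{thm3}, and let $\HH=\HH^{\sst}$. To a factor of class $u$ and weight $w$, attach the number
\[\theta:=w+\tfrac12\chi(u,v-u)-\delta(u)=\widetilde w+\tfrac12\chi(u,v)-\delta(u).\]
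It is additive under $m$. It vanishes on the weight $\delta(v)$ part $\HH^{(1)}$ of $\HH_v$. In this section, all tuples have sum $v$ and all elements have total $\theta$ equal to zero.

\subsection{A quotient of the KHA}
Let $\HH^{(2)}\subset\bigoplus\HH_{(a,b)}$ be the part with $\theta_a<0$, and put $D=m(\HH^{(2)})$. Let $\Sym_0\subset\Sym(P)_v$ be the part where every factor has $\theta=0$.

\begin{prop}\label{quotient}
The Hall product induces an isomorphism $\Sym_0\cong\HH^{(1)}/D$.
\end{prop}

\begin{proof}
Let $\HH^{(3)}\subset\bigoplus\HH_{(a,b,c)}$ be the part with $\theta_a<0$ and $\theta_a+\theta_b<0$. It suffices to show that the complex
\[\HH^{(3)}\xrightarrow{(m\boxtimes1-1\boxtimes m,\ 0)}\HH^{(2)}\oplus\Sym_0\xrightarrow{\ m\ }\HH^{(1)}\to0\]
is exact. We may check this after passing to $\gr$.

By Subsection \ref{parta}, each term is then a sum of symmetric powers of $\gr P$. Filter it further by the total number $n$ of factors $\gr P$. By \eqref{principle} and the PBW theorem for $\F$, the map $m$ preserves this finite filtration and induces the product of the symmetric algebra.

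The new graded complex is obtained by taking $\mathfrak S_n$-coinvariants of a direct sum of complexes. There is one for each tuple $\bu$ of length $n$ and each choice of weights. If all $\theta_j$ vanish, this complex is an isomorphism from a part of $\Sym_0$ to a part of $\HH^{(1)}$.

Otherwise, it is the corresponding component of $\gr P_\bu$ tensored with
\[\bigoplus_{I\subsetneq I'}\Q\to\bigoplus_I\Q\to\Q\to0,\]
where $I$ and $I'$ run over the subsets of $\{1,\dots,n\}$ with $\sum_{j\in I}\theta_j<0$. This is the end of the augmented chain complex of the poset of such subsets. The poset contains $I_-=\{j:\theta_j<0\}$. It is connected, because $I\supset I\cap I_-\subset I_-$. So the complex is exact.
\end{proof}

\subsection{Quasi-BPS categories}

\subsubsection{}
We now regard $\MM_v^{\sst}$ as a quasi-smooth derived stack. \'Etale locally on its good moduli space, it is the derived zero locus $\iota:\mathcal U\to\Y$ of a section of a vector bundle $V$. Here $\Y$ is the quotient of a smooth affine scheme by a reductive group.

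A map $\nu:B\mathbb G_m\to\mathcal U$ gives a graded sheaf $\bigoplus_nE_n$, and we put $\delta(\nu)=\sum_nn\,\delta([E_n])$. Let $\Omega=\nu^*\iota^*(\mathbb L_\Y\oplus V^\vee)$. The category $\mathbb M(v;\delta)\subset D^b(\MM_v^{\sst})_{\delta(v)}$ consists of the complexes $\mathcal A$ such that, in these charts and for all $\nu$,
\begin{equation}\label{window}
\wt(\nu^*\iota^*\iota_*\mathcal A)\subset\Big[\tfrac12\wt\det\Omega^{<0},\ \tfrac12\wt\det\Omega^{>0}\Big]+\delta(\nu),
\end{equation}
see \cite{P,PT2,BPT}. Genericity of $H$ makes the tangent complex symmetric at closed points. In our normalization, the main theorem of \cite{BPT}, stated in \S1.2.2 there, gives the following.

\begin{thm}[Bu--P\u adurariu--Toda]\label{bpt}
The category $D^b(\MM_v^{\sst})_{\delta(v)}$ has a semi-orthogonal decomposition whose last summand is $\mathbb M(v;\delta)$. Each other summand is embedded by the Hall product. It is a subcategory of $D^b(\MM_\bu^{\sst})$, for a refinement $\bu$ of length $k\geq2$, with fixed weights satisfying $\theta_1/|u_1|<\dots<\theta_k/|u_k|$.
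\end{thm}

\subsubsection{}\label{orth}
We also need the weight estimate behind the semi-orthogonality:
\[\RHom\big(\mathcal A,m_{a,b}(\mathcal B)\big)=0\quad\text{for }\mathcal A\in\mathbb M(v;\delta)\text{ and any }\mathcal B\text{ with }\theta_a<0.\]
We recall the argument. It is local on the good moduli space, so we work in a chart. Let $\nu$ put $A$ in degree $1$ and $B$ in degree $0$.

The Koszul equivalence $\Phi$ identifies $D^b(\mathcal U)$ with graded matrix factorizations on the total space of $V^\vee$, and $\Phi(\mathcal A)$ restricts to $\iota_*\mathcal A$ on $\Y$. Up to shift, $\Phi$ takes $p_*q^*$ to $\tilde p_*\tilde q^*\big(-\otimes\det(V^{>0})^\vee\big)$, where $\tilde p$ and $\tilde q$ form the attracting correspondence of the total space. See \cite[Section 2.4]{To} and the proof of \cite[Proposition 3.1]{P}.

Functions on an attracting locus have nonpositive weights. By adjunction for $\tilde p$, the morphisms therefore vanish if the weight of $\mathcal B\otimes t\otimes\det(V^{>0})^\vee$ is below the interval \eqref{window}. Now $\mathbb L_{\mathcal U}=\mathbb L_\Y-V^\vee$ in K-theory, and $\wt\det\mathbb L_{\mathcal U}^{<0}=\chi(a,b)$. So the condition reads
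\[w_a+\chi(a,b)<\tfrac12\chi(a,b)+\delta(a),\]
which is $\theta_a<0$.

\subsection{Proof of Theorem \ref{thm3}}
Let $\mathbb D$ be generated by the summands in Theorem \ref{bpt} other than $\mathbb M(v;\delta)$. It is the right orthogonal of $\mathbb M(v;\delta)$, and
\[K_i(\mathbb M(v;\delta))_\Q=\HH^{(1)}/K_i(\mathbb D)_\Q.\]
For each of its summands we have $\sum_j\theta_j=0$, hence $\theta_1<0$. So $K_i(\mathbb D)_\Q\subset D$. By Subsection \ref{orth}, every functor $m_{a,b}$ with $\theta_a<0$ lands in $\mathbb D$, which gives the opposite inclusion.

Proposition \ref{quotient} now identifies $K_i(\mathbb M(v;\delta))_\Q$ with $\Sym_0$. A factor of class $u$ has $\theta=0$ exactly in weight $\delta(u)-\frac12\chi(u,v-u)$, and this weight occurs only if it is an integer. When it is an integer for every factor, Theorem \ref{thm1}(b) identifies the corresponding part of $P_\bu$ with $\BPS_\bu$, compatibly with permutations. \qed

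\end{document}
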